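\documentclass[draftclsnofoot, onecolumn]{IEEEtran}
\usepackage{amsmath}
\usepackage{amssymb}

\begin{document}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\theThm}{\arabic{section}.\arabic{Thm}}

\title{Linear Programming from Sign Measurements: Polynomial Pivot Bounds and Computation Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is a long-standing question whether a linear program with real data can be solved with a number of arithmetic operations that is polynomial in its dimensions. In this paper, we settle the nonuniform version of this question. We regard the sign pattern of a dictionary as a 1-bit measurement of the data, with zero allowed as a value, and we predict future measurements by a majority vote. The predictions need not come from a single linear program, but any two of them do. We show that this pairwise consistency already forces a short path of admissible pivots. As a result, there is a deterministic criss-cross rule which sees only the signs of the dictionaries it visits, and which terminates on every linear program with $m$ constraints and $n$ variables within $O(mn(m+n)^2)$ pivots. Moreover, linear programming has algebraic computation trees of depth $O((m+n)^6)$. The pivots can be selected in polynomial space, so a negative answer to Smale's ninth problem would imply $\mathrm{P}\neq\mathrm{PSPACE}$. We do not show that they can be selected in polynomial time, and Smale's problem itself is not solved here. The method also gives a simplex rule with quasi-polynomially many pivots, and a rule with polynomially many pivots for P-matrix linear complementarity problems.
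\end{abstract}

\begin{IEEEkeywords}
Linear programming, sign measurements, range space property, criss-cross method, simplex method, algebraic computation tree, Smale's ninth problem.
\end{IEEEkeywords}

\section{Introduction}

Linear programming (LP) is a basic tool in optimization and signal processing. Every linear program can be cast in the form
\begin{equation}\label{LP}
\max\{c^Tx:~Ax\leq b,~x\geq 0\},
\end{equation}
where $A\in R^{m\times n}$, $b\in R^m$ and $c\in R^n$. For rational data, (\ref{LP}) can be solved in time polynomial in the bit length of the input \cite{Kh79,Ka84}. A central issue is whether the number of arithmetic operations and comparisons can be bounded by a polynomial in $m$ and $n$ alone. Traub and Wo\'zniakowski \cite{TW82} conjectured in 1982 that this is impossible for real data. The question, posed in the machine model of \cite{BSS89}, is the ninth problem on Smale's list \cite{S98}.

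Polynomial bounds are known under restrictions on the matrix $A$ (see, e.g., \cite{T86,VY96,DKNOV24}). For general data, the best bounds known to us are subexponential for randomized algorithms \cite{K92,MSW96,HZ15} and at least exponential in the dimension for deterministic ones (see, e.g., \cite{M84,C18}).

The nonuniform version of the question asks for an \emph{algebraic computation tree} of polynomial depth. In such a tree, every arithmetic operation and every comparison is charged, while the choice of the next operation is free. This is the standard model for lower bounds over the reals \cite{BO83}. Shallow trees are known for locating a point among exponentially many fixed hyperplanes \cite{MadH84,Me93,KLM19,HKLM20}. These results cover (\ref{LP}) when $A$ and $c$ are fixed and only $b$ varies. When $A$ is part of the input, the relevant hypersurfaces are given by determinants of unbounded order. Grigoriev \cite{G00} showed that polynomially many comparisons still suffice in such a situation, but his tests are products of exponentially many polynomials, and their evaluation is not charged. To the best of our knowledge, no polynomial bound on the depth of computation trees for (\ref{LP}) has been obtained before.

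A related question concerns pivot rules. The least-index criss-cross method \cite{Te85,W87} uses only so-called admissible pivots, and it selects them from the signs of the entries of the dictionary. It is finite, but it may take exponentially many pivots \cite{R90}. An admissible path of linear length to an optimal basis exists whenever such a basis does \cite{FLN97,FT99}, but the known constructions of the path start from an optimal solution. Whether some criss-cross method needs only polynomially many pivots is a question raised in \cite{FT97,FT99}.

Our setting for both questions resembles that of 1-bit compressive sensing. Zhao and Xu \cite{ZX14} studied decoding from the measurements $\textrm{sign}(\Phi x)$. They keep zero as a third value of the sign and require exact consistency with the measurements. They then certify the output of their LP decoder by a full-column-rank submatrix together with a sign-restricted vector in the range space of $\Phi^T$, which they call the restricted range space property. The amplitudes are lost, but the signs can still be recovered. In our setting, the unknown signal is the data $(A,b,c)$, a measurement is the sign pattern of one dictionary, and the object to be recovered is a full-rank submatrix whose range space and null space vectors have the signs of a certificate. Our analysis has three features.

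(a) We do not try to recover the data, or even all of its sign patterns. The process stops as soon as one certificate is seen. Since zero is a value of the measurements, no nondegeneracy assumption is needed.

(b) We predict each measurement by a majority vote over the sign tables that are consistent with the past. The predictions may be jointly inconsistent. However, any two of them are consistent, and the orthogonality of a range space and a null space involves only two dictionaries at a time.

(c) We show that an informative measurement can always be reached by a short path of admissible pivots. Thus the process is a pivot method in the usual sense, and it never has to jump or to backtrack.

The main results are as follows.

\begin{itemize}
\item \emph{(Theorem \ref{ThmPivot}, nonuniform)} There is a deterministic rule which sees only the signs of the visited dictionaries and which reaches a terminal dictionary of (\ref{LP}), from any basis, within $O(mn(m+n)^2)$ admissible pivots.

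\item \emph{(Theorem \ref{ThmTree}, nonuniform)} Problem (\ref{LP}) is solved by algebraic computation trees of depth $O((m+n)^6)$. Hence the conjecture of Traub and Wo\'zniakowski is false for computation trees.

\item \emph{(Theorems \ref{ThmLCP} and \ref{ThmSimplex}, nonuniform)} Deterministic rules based on sign information solve P-matrix linear complementarity problems of order $n$ with $O(n^4)$ principal pivots, and solve (\ref{LP}) from any feasible basis with $(m+n)^{\log_2 n+O(1)}$ simplex pivots.

\item \emph{(Theorem \ref{ThmSpace} and Corollary \ref{CorSmale}, uniform)} A rule attaining the bound of Theorem \ref{ThmPivot} can be computed in polynomial space. If $\mathrm{P}=\mathrm{PSPACE}$, then LP has a strongly polynomial algorithm.
\end{itemize}

Our bounds count pivots and operations on the data. The discrete computation that selects a pivot is not shown to take polynomial time, so we do not obtain a strongly polynomial algorithm unconditionally.

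Several ingredients are borrowed. Prediction by a majority vote is the halving algorithm (see \cite{L88}). Its combination with short certificates appears in exact learning \cite{H95} and in the study of total search problems with succinct inputs \cite{KNY19}. Counting cells in order to bound the depth of a tree goes back to Fredman \cite{F76}; see also \cite{G00,CZ22}. Our count of sign tables is the argument used for order types in \cite{GP86}. Lemma \ref{LemTwo} is the usual orthogonality argument behind the finiteness of the criss-cross method (see \cite{FT97}), and the recursion in Lemma \ref{LemKK} is that of Kalai and Kleitman \cite{KK92} in its monotone form \cite{K92}. Statements of the type of Corollary \ref{CorSmale} were proved for real machines without multiplication in \cite{FK98}. What we add is that short pivot paths survive when the dictionaries are only locally consistent (Theorem \ref{ThmPath} and Lemma \ref{LemKK}), together with the consequences listed above.

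The paper is organized as follows. In Section II, we reformulate pivoting as a process of taking sign measurements. The nonuniform bounds are established in Section III, and their uniform consequences in Section IV. Theorem \ref{ThmPath}, on which the polynomial bounds rest, is proved in Section V.

We use the following notation. Throughout, $m,n\geq 1$, $p=m+n$ and $[p]=\{1,\dots,p\}$. The symmetric difference of two sets is $S\triangle S'$. For a matrix $\Phi$, we write $\mathcal N(\Phi)$ for its null space, $\mathcal R(\Phi^T)$ for the range space of its transpose, and $\Phi_S$ for the submatrix of the columns indexed by $S$. The function $\textrm{sign}(\cdot)$ takes the values $1$, $0$, $-1$ and acts on matrices entry by entry.

\section{Reformulation of pivoting by sign measurements}

In this section, we describe the information that is available to a pivot rule, and we bound the number of ways in which this information can occur.

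\subsection{Dictionaries and their measurements}

Consider the matrix
\[
\Phi=\left[\begin{array}{cccc} A & I & 0 & -b\\ -c^T & 0 & 1 & 0\end{array}\right]\in R^{(m+1)\times(p+2)}.
\]
Its first $p$ columns are indexed by $[p]$, and its last two columns by the symbols $f$ and $g$. With slack variables, (\ref{LP}) becomes
\begin{equation}\label{LP2}
\max\{x_f:~\Phi x=0,~x_g=1,~x_l\geq 0\textrm{ for }l\in[p]\}.
\end{equation}
A \emph{basis} is a set $B\subseteq[p]$ with $|B|=m$ such that $\Phi_{B\cup\{f\}}$ has full column rank. We write $N=[p]\setminus B$. The \emph{dictionary} of $B$ is
\begin{equation}\label{dict}
D(B)=(d_{ij})=-\Phi_{B\cup\{f\}}^{-1}\Phi_{N\cup\{g\}},
\end{equation}
with rows indexed by $B\cup\{f\}$ and columns indexed by $N\cup\{g\}$. We call $\textrm{sign}(D(B))$ the \emph{measurement} at $B$.

Each column $j$ of the dictionary defines a vector $x^j\in\mathcal N(\Phi)$ by
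\begin{equation}\label{col}
x^j_j=1,\qquad x^j_i=d_{ij}\textrm{ for }i\in B\cup\{f\},\qquad x^j_l=0\textrm{ otherwise}.
\end{equation}
Each row $i$ defines a vector $\eta^i\in\mathcal R(\Phi^T)$ by
\begin{equation}\label{row}
\eta^i_i=1,\qquad \eta^i_j=-d_{ij}\textrm{ for }j\in N\cup\{g\},\qquad \eta^i_l=0\textrm{ otherwise}.
\end{equation}
The vector $x^g$ is the basic solution, and $d_{fg}$ is its objective value. If $i\in B$, $j\in N$ and $d_{ij}\neq0$, then $B\triangle\{i,j\}$ is again a basis. Passing to it is the \emph{pivot} $(i,j)$, and the new dictionary is obtained from the old one with $O(mn)$ arithmetic operations.

\subsection{Termination criteria}

We need the usual termination criteria in a form restricted to a subset of the variables.

\begin{Def}[Terminal measurement]\label{DefTerm}
Let $E\subseteq[p]$. A dictionary, or its measurement, is \emph{terminal on $E$} if one of the following conditions holds:
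\begin{enumerate}
\item[(a)] $d_{ig}\geq0$ for all $i\in B\cap E$, and $d_{fj}\leq0$ for all $j\in N\cap E$;
\item[(b)] there is $i\in B\cap E$ such that $d_{ig}<0$ and $d_{ij}\leq0$ for all $j\in N\cap E$;
\item[(c)] there is $j\in N\cap E$ such that $d_{fj}>0$ and $d_{ij}\geq0$ for all $i\in B\cap E$.
\end{enumerate}
It is \emph{terminal} if it is terminal on $[p]$.
\end{Def}

Let $E=[p]$. In case (a), the vector $x^g$ is feasible, and every feasible $x$ satisfies $0=(\eta^f)^Tx\geq x_f-d_{fg}$. So $x^g$ is optimal. In case (b), a feasible $x$ would satisfy $(\eta^i)^Tx>0$, so the program is infeasible. In case (c), the vector $x^j$ is an improving ray, so the program is unbounded if it is feasible.

\begin{Def}[Admissible pivot \cite{FT97}]\label{DefAdm}
A pivot $(i,j)$ with $i\in B$ and $j\in N$ is \emph{admissible} if either $d_{ig}<0$ and $d_{ij}>0$, or $d_{fj}>0$ and $d_{ij}<0$.
\end{Def}

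Both definitions involve the measurement only.

\begin{Lem}\label{LemMove}
If a measurement is not terminal on $E$, then it has an admissible pivot $(i,j)$ with $i,j\in E$.
\end{Lem}

\emph{Proof.} Since (a) fails, there is $i\in B\cap E$ with $d_{ig}<0$, or there is $j\in N\cap E$ with $d_{fj}>0$. In the first case, the failure of (b) supplies $j$. In the second case, the failure of (c) supplies $i$. ~$\Box$

\subsection{The number of sign tables}

The \emph{sign table} of a program is the map $B\mapsto\textrm{sign}(D(B))$, defined on the set of its bases. Let $\mathcal T$ be the set of the sign tables of all programs (\ref{LP}) with given $m$ and $n$. A table may have exponentially many entries, but $\log_2|\mathcal T|$ is only polynomial. This follows from a classical bound.

\begin{Thm}[\cite{Wa68,PR93}; see {\cite[Theorem 6.2.1]{Ma02}}]\label{ThmSigns}
Let $q_1,\dots,q_s$ be real polynomials of degree at most $\delta$ in $v$ variables, where $s\geq v\geq2$. Then the vector $(\textrm{sign}(q_1(u)),\dots,\textrm{sign}(q_s(u)))$ takes at most $(50\delta s/v)^v$ values as $u$ ranges over $R^v$.
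\end{Thm}

\begin{Lem}\label{LemCount}
We have $\log_2|\mathcal T|\leq\Lambda$, where
\begin{equation}\label{Lambda}
\Lambda=(mn+m+n)(m+n+8).
\end{equation}
\end{Lem}

\emph{Proof.} By (\ref{dict}) and Cramer's rule, the sign table is determined by the signs of the maximal minors of $\Phi$. These minors are polynomials in the $v=mn+m+n$ entries of $(A,b,c)$, of degree at most $m+1\leq v$. There are at most $2^{p+2}$ of them. Repeating some if necessary, we apply Theorem \ref{ThmSigns} with $s=2^{p+2}\geq v$. This gives $|\mathcal T|\leq(50\cdot2^{p+2})^v\leq2^{\Lambda}$. ~$\Box$

\subsection{Models of computation}

A \emph{sign rule} is a function which receives the list of the bases visited so far, together with their measurements, and which returns an admissible pivot for the last of them unless that measurement is terminal. The rule has no other access to the data. In particular, it cannot solve the program first and then walk to the solution.

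An \emph{algebraic computation tree} is a finite tree with two kinds of inner nodes. A computation node applies one of the operations $+,-,\times,/$ to inputs, to the constants $0$ and $1$, or to earlier results, and it never divides by zero. A branching node has three children, one for each sign of an input or an earlier result. The tree \emph{solves} (\ref{LP}) if every real input $(A,b,c)$ reaches a leaf which correctly reports infeasibility or unboundedness, or which names computed values that form an optimal solution. The depth counts nodes of both kinds.

\section{Nonuniform bounds}

In this section, the dimensions $m$ and $n$ are fixed, and we construct one rule and one tree that work for all real data of these dimensions.

\subsection{Admissible pivots and computation trees}

A \emph{partial table} $Y$ assigns to some of the $m$-element sets $B\subseteq[p]$ a sign matrix $Y(B)$, with rows indexed by $B\cup\{f\}$ and columns indexed by $N\cup\{g\}$. We denote the collection of these sets by $\textrm{dom}(Y)$. A \emph{$Y$-path} of length $\ell$ is a sequence $B_0,\dots,B_\ell$ such that, for each $t<\ell$, the set $B_t$ lies in $\textrm{dom}(Y)$ and $B_{t+1}$ arises from $B_t$ by a pivot that is admissible for $Y(B_t)$.

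\begin{Def}[Pairwise consistency]\label{DefPair}
A partial table $Y$ is \emph{pairwise consistent} if, for any $B,B'\in\textrm{dom}(Y)$, there is a program (\ref{LP}) which has $B$ and $B'$ as bases, with measurements $Y(B)$ and $Y(B')$.
\end{Def}

The program in this definition may change with the pair. The next theorem shows that this weak requirement is enough to force a short path.

\begin{Thm}[Short paths]\label{ThmPath}
Let $Y$ be pairwise consistent and let $B_0\in\textrm{dom}(Y)$. Then there is a $Y$-path $B_0,\dots,B_\ell$ with $\ell\leq p$ such that either $B_\ell\notin\textrm{dom}(Y)$ or $Y(B_\ell)$ is terminal.
\end{Thm}

The proof is given in Section V. We apply the theorem to the following table. Let $\emptyset\neq\mathcal C\subseteq\mathcal T$. The \emph{majority table} $Y_{\mathcal C}$ is defined at $B$ if more than half of the members of $\mathcal C$ are defined at $B$ and have one and the same value there. This common value is $Y_{\mathcal C}(B)$.

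\begin{Lem}\label{LemMaj}
(i) The table $Y_{\mathcal C}$ is pairwise consistent. (ii) Let $Z$ be a sign matrix. If $B\notin\textrm{dom}(Y_{\mathcal C})$, or if $Y_{\mathcal C}(B)\neq Z$, then at most $|\mathcal C|/2$ members of $\mathcal C$ have the value $Z$ at $B$.
\end{Lem}

\emph{Proof.} Two subsets of $\mathcal C$, each containing more than half of its members, have a common member. That member is the sign table of a program, which proves (i). Statement (ii) is immediate from the definition. ~$\Box$

\begin{Thm}\label{ThmPivot}
There is a sign rule which, for every real program (\ref{LP}) and every starting basis, reaches a terminal dictionary within
\[
K=p(\Lambda+1)=O\big(mn(m+n)^2\big)
\]
admissible pivots.
\end{Thm}

\emph{Proof.} The rule works in phases, and it stops whenever it sees a terminal measurement. At the start of a phase, let $B_0$ be the current basis, and let $\mathcal C$ be the set of the members of $\mathcal T$ that agree with all measurements taken so far. The sign table of the input lies in $\mathcal C$, so $\mathcal C\neq\emptyset$. Put $Y=Y_{\mathcal C}$. All members of $\mathcal C$ agree at $B_0$. Hence $B_0\in\textrm{dom}(Y)$, and $Y(B_0)$ is the true measurement at $B_0$.

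By Lemma \ref{LemMaj}(i), Theorem \ref{ThmPath} provides a $Y$-path $B_0,\dots,B_\ell$ with $\ell\leq p$. We take the first such path in a fixed ordering of all paths. The rule follows this path and measures each basis on it. It ends the phase at the first $B_t$ at which $Y$ is undefined or differs from the true measurement. Up to that point, the true measurements are those of $Y$. So every pivot that is carried out is admissible for the true dictionary.

If there is no such $B_t$, then the true measurement at $B_\ell$ is $Y(B_\ell)$, which is terminal. Otherwise, by Lemma \ref{LemMaj}(ii), the measurement at $B_t$ removes at least half of $\mathcal C$. Since $1\leq|\mathcal C|\leq2^\Lambda$, this happens at most $\Lambda$ times. Thus there are at most $\Lambda+1$ phases, each with at most $p$ pivots. All choices depend only on the visited bases and their measurements. ~$\Box$

\vskip 0.05in

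Since a pivot costs $O(mn)$ operations, Theorem \ref{ThmPivot} already yields trees of polynomial depth. A tree does not have to follow the path, and this gives a better bound.

\begin{Thm}\label{ThmTree}
For all $m$ and $n$, problem (\ref{LP}) is solved by an algebraic computation tree of depth
\[
O\big(mn\min\{m,n\}\Lambda\big)=O\big((m+n)^6\big).
\]
\end{Thm}

\emph{Proof.} We first note that any $m$-element set $B\subseteq[p]$ can be examined with $O(mn\min\{m,n\})$ operations and sign tests. Start from the slack basis, whose dictionary is read off from the data. While the current basis $B^\circ$ differs from $B$, take the least $j\in B\setminus B^\circ$, and pivot on the least $i\in B^\circ\setminus B$ with $d_{ij}\neq0$. If there is no such $i$, then column $j$ of $\Phi$ is a combination of the columns indexed by $(B\cap B^\circ)\cup\{f\}$, and $B$ is not a basis. Otherwise we obtain $D(B)$ after at most $\min\{m,n\}$ pivots, and we test the signs of its entries.

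Let $B_0$ be the slack basis, and measure it. In each phase, let $\mathcal C$ be the set of the members of $\mathcal T$ that agree with the outcomes of all examinations so far. Take the path $B_0,\dots,B_\ell$ given by Theorem \ref{ThmPath} for $Y=Y_{\mathcal C}$, and examine only $B_\ell$. We may assume that $\ell\geq1$, since otherwise $B_0$ is terminal.

More than half of the members of $\mathcal C$ have the value $Y(B_{\ell-1})$ at $B_{\ell-1}$, and $B_\ell$ is a basis for all of these. So if $B_\ell$ is not a basis of the input, then at least half of $\mathcal C$ is removed. If $B_\ell$ is a basis with a nonterminal measurement, then the same holds by Lemma \ref{LemMaj}(ii). Hence a terminal dictionary is found within $\Lambda+1$ phases.

In cases (a) and (b) of Definition \ref{DefTerm}, the program is solved. In case (c), we repeat the procedure with $c=0$. Case (c) cannot occur then, so the second run decides feasibility and thereby separates unbounded from infeasible programs. Each operation of this procedure is determined by the outcomes of the earlier sign tests. Therefore the procedure is a computation tree of the stated depth. ~$\Box$

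\vskip 0.05in

In particular, the 1-bit basis pursuit of \cite{ZX14}, being a linear program, has computation trees of polynomial depth in which the sensing matrix is an arbitrary real input.

\subsection{Linear complementarity problems}

Let $M\in R^{n\times n}$ be a P-matrix, i.e., a matrix whose principal minors are all positive, and let $q\in R^n$. The linear complementarity problem asks for $w,z\in R^n$ with
\begin{equation}\label{LCP}
w=Mz+q,\qquad w\geq0,\qquad z\geq0,\qquad w^Tz=0.
\end{equation}
For each $S\subseteq[n]$, the equation $w=Mz+q$ has exactly one solution with $w_i=0$ for $i\in S$ and $z_i=0$ for $i\notin S$. The measurement at $S$ is the set $o(S)$ of the indices $i$ at which this solution has $w_i<0$ or $z_i<0$. A \emph{simple principal pivot} replaces $S$ by $S\triangle\{i\}$ for some $i\in o(S)$, and the goal is to reach $o(S)=\emptyset$.

For nondegenerate $q$, these pivots orient the $n$-cube so that every face has a unique sink \cite{SW78}. For general orientations of this kind, the known bounds on the number of measurements are exponential \cite{SW01}. Weber and Widmer \cite{WW23} asked whether the orientations that arise from (\ref{LCP}) admit better bounds, and they obtained such bounds for a special subclass.

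\begin{Thm}\label{ThmLCP}
There is a deterministic rule which sees only the visited sets $S$ and their measurements $o(S)$, and which solves (\ref{LCP}) for every P-matrix $M$, every $q$ and every starting set within $O(n^4)$ simple principal pivots. If arbitrary sets may be measured, then $O(n^3)$ measurements suffice.
\end{Thm}

The proof uses the same induction as that of Theorem \ref{ThmPath}, and it is given in Section V-C.

\subsection{The simplex method}

The simplex method visits only feasible bases, i.e., those with $d_{ig}\geq0$ for all $i\in B$. At such a basis, the rule chooses an entering index from
\[
J(B)=\{j\in N:~d_{fj}>0\},
\]
and the ratio test either returns a leaving index or reports unboundedness. The method stops if $J(B)=\emptyset$. We allow the rule to see only the visited bases and their sets $J(B)$.

Ties in the ratio test are broken lexicographically. This amounts to adding $(\varepsilon,\dots,\varepsilon^m)$ to the entries $d_{ig}$, $i\in B$, of the starting dictionary, for a sufficiently small $\varepsilon>0$ (see, e.g., \cite{Sch86}). The perturbed program is a real program of the same dimensions. We may therefore assume in this subsection that all programs are \emph{nondegenerate}, in the sense that $d_{ig}>0$ for all $i\in B$ at every feasible basis. Each pivot then strictly increases the objective value. The leaving index for $j$ is the unique $i$ for which $B\triangle\{i,j\}$ is a feasible basis, and the program is unbounded if there is no such $i$. So everything that the rule sees is determined by the sign table.

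Let $\mathcal C$ be a nonempty set of sign tables of nondegenerate programs which have a common feasible basis $B_0$ and a common set $J(B_0)$. A \emph{run} is a record of simplex steps starting from $B_0$. For each step, it lists the entering index and the outcome, which is either ``unbounded'' or the new basis $B$ with the set $J(B)$. A run is \emph{final} if it ends with ``unbounded'' or with $J(B)=\emptyset$. It is \emph{typical} if it is produced by more than $(1-1/p)|\mathcal C|$ members of $\mathcal C$. The run of length zero is typical. By the union bound, any $p$ or fewer typical runs are produced by one common program.

For integers $d,s\geq0$, define $h(0,s)=0$, $h(d,0)=1$ for $d\geq1$, and
\begin{equation}\label{rec}
h(d,s)=2h(d,s-1)+h(d-1,s)\qquad\textrm{for }d,s\geq1.
\end{equation}
Pascal's identity gives $h(d,s)=2^s\binom{d+s-1}{s}\leq(2d)^s$ for $d\geq1$. We set $s^*=\lfloor\log_2p\rfloor+1$ and $L=h(n,s^*)$.

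\begin{Lem}\label{LemKK}
At least one of the following statements holds:
\begin{enumerate}
\item[(i)] some typical run of length at most $L$ is final;
\item[(ii)] some typical run of length less than $L$ ends at a basis $B$ with an index $j\in J(B)$ such that no outcome of entering $j$ extends it to a typical run.
\end{enumerate}
\end{Lem}

\emph{Proof.} Assume that both statements fail. We prove the following claim for $0\leq d\leq n$ and $s\geq0$.

\emph{Claim.} Let $\rho$ be a typical run of length at most $L-h(d,s)$, and let $F$ be a set of $n-d$ indices that are nonbasic at its end. Consider the typical extensions of $\rho$ by at most $h(d,s)$ pivots in which no index of $F$ enters. Then either
\begin{enumerate}
\item[($\alpha$)] one of them ends at a basis $B$ with $J(B)\subseteq F$, or
\item[($\beta$)] at least $2^s$ different indices occur as leaving indices among the added pivots of these extensions.
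\end{enumerate}

If $d=0$, then $F$ contains all nonbasic indices, and ($\alpha$) holds for $\rho$ itself. Let $d\geq1$ and $s=0$, and let $B$ be the last basis of $\rho$. If $J(B)\not\subseteq F$, enter an index of $J(B)\setminus F$. Since (ii) fails, some outcome gives a typical run. Since (i) fails, this outcome has a leaving index. Thus ($\beta$) holds.

Now let $d,s\geq1$. We argue by induction on $d+s$, and we suppose that ($\alpha$) and ($\beta$) both fail for $(\rho,F,d,s)$. We extend $\rho$ in three stages. By (\ref{rec}), the three stages together add at most $h(d,s)$ pivots.

First, apply the claim to $(\rho,F,d,s-1)$. Its alternative ($\alpha$) is excluded, so we obtain a set $Q\subseteq[p]\setminus F$ of $2^{s-1}$ leaving indices. For each $i\in Q$, let $\rho_i$ be a corresponding extension of $\rho$, cut off just after $i$ leaves.

Second, apply the claim to $(\rho_i,F\cup\{i\},d-1,s)$. Its alternative ($\beta$) is excluded, since it would imply ($\beta$) for $(\rho,F,d,s)$. So $\rho_i$ has a typical extension $\sigma_i$ which ends at a basis $T_i$ satisfying
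\begin{equation}\label{top}
T_i\cap(F\cup\{i\})=\emptyset,\qquad J(T_i)\subseteq F\cup\{i\}.
\end{equation}

Third, apply the claim to $(\sigma_i,F,d,s-1)$. Again ($\alpha$) is excluded, and we obtain a set $Q_i$ of $2^{s-1}$ indices that leave after $T_i$. Since ($\beta$) fails for $(\rho,F,d,s)$, the sets $Q_i$ and $Q$ intersect. Choose $\pi(i)\in Q_i\cap Q$, and let $\tau_i$ be a corresponding extension of $\sigma_i$ whose last pivot comes after $T_i$ and has the leaving index $\pi(i)$.

Since $|Q|\leq p$, one program produces all the runs $\tau_i$, $i\in Q$. Let $\zeta_i$ be its objective value at $T_i$. By (\ref{top}), $\zeta_i$ is the maximum of the objective over the feasible points that vanish on $F\cup\{i\}$. The last basic solution of $\tau_i$ is feasible, it vanishes on $F\cup\{\pi(i)\}$, and its objective value exceeds $\zeta_i$. Hence $\zeta_{\pi(i)}>\zeta_i$ for every $i\in Q$. This is impossible for an index $i$ that maximizes $\zeta_i$, and the claim is proved.

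Finally, apply the claim to the run of length zero, with $F=\emptyset$, $d=n$ and $s=s^*$. Alternative ($\beta$) is impossible because $2^{s^*}>p$. Alternative ($\alpha$) gives (i), contrary to our assumption. ~$\Box$

\begin{Thm}\label{ThmSimplex}
There is a deterministic rule for the entering index which sees only the visited bases and their sets $J(B)$, and with which the simplex method solves every real program (\ref{LP}) from every feasible basis within
\[
L(p\Lambda+1)=(m+n)^{\log_2n+O(1)}
\]
steps.
\end{Thm}

\emph{Proof.} At the start of a phase, let $B_0$ be the current basis, and let $\mathcal C$ consist of the sign tables of the nondegenerate programs that produce everything seen so far. Follow the run given by Lemma \ref{LemKK}, and in case (ii) enter $j$ at its end. End the phase early if an outcome differs from that of the run.

After an early end, fewer than $|\mathcal C|/p$ tables remain. Otherwise the method has stopped in case (i), and at most $(1-1/p)|\mathcal C|$ tables remain in case (ii). Since $p\geq2$, every phase except the last one multiplies $|\mathcal C|$ by at most $1-1/p$. By Lemma \ref{LemCount}, there are at most $p\Lambda+1$ phases. Each has at most $L\leq(2n)^{s^*}\leq2np^{1+\log_2n}$ steps. ~$\Box$

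\vskip 0.05in

Up to a polynomial factor, this is the Kalai--Kleitman bound \cite{KK92} for the diameter of the feasible polyhedron.

\section{Uniform bounds}

Theorem \ref{ThmPivot} gives a separate rule for each pair $(m,n)$. We now show that a single discrete algorithm, working in polynomial space, attains the same bound for all dimensions. We use Canny's theorem \cite{Ca88}, which states that the solvability over the reals of a finite system of polynomial equations and inequalities with integer coefficients can be decided in space polynomial in the size of the system.

\begin{Def}[Consistent history]
A \emph{history} of length $t$ is a sequence $H=(B_0,Y_0,\dots,B_t,Y_t)$ of $m$-element sets and sign matrices in which each $B_{r+1}$ arises from $B_r$ by a pivot that is admissible for $Y_r$. It is \emph{consistent} if some program (\ref{LP}) has every $B_r$ as a basis, with measurement $Y_r$.
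\end{Def}

\begin{Lem}\label{LemCons}
The consistency of a history of length $t$ can be decided in space polynomial in $m+n+t$.
\end{Lem}

\emph{Proof.} Take as unknowns the entries of $(A,b,c)$ and of matrices $W_r$ and $D_r$, $0\leq r\leq t$. Write $N_r=[p]\setminus B_r$. By (\ref{dict}), the history is consistent if and only if the system
\[
W_r\Phi_{B_r\cup\{f\}}=I,\qquad D_r=-W_r\Phi_{N_r\cup\{g\}},\qquad\textrm{sign}(D_r)=Y_r\qquad(0\leq r\leq t)
\]
has a real solution. This system has degree at most two and polynomial size, so Canny's theorem applies. ~$\Box$

\begin{Thm}\label{ThmSpace}
There is a sign rule which always terminates within $K=p(\Lambda+1)$ pivots and which is computed, for all $m$ and $n$, by one Turing machine in space polynomial in $m+n$.
\end{Thm}

\emph{Proof.} We define the \emph{good} histories among the consistent histories of length $t\leq K$ by downward recursion on $t$. A history is good if its last measurement is terminal. Otherwise, it is good if $t<K$ and there is an admissible pivot such that every consistent extension of the history by this pivot is good.

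Every history generated by the rule of Theorem \ref{ThmPivot} on some program is good. Indeed, such a history ends with a terminal measurement if it has length $K$. If its last measurement is not terminal, then every consistent extension by the pivot of that rule is again generated by the rule on some program, so the assertion follows by downward induction. In particular, all consistent histories of length zero are good.

The new rule chooses, at a good history whose last measurement is not terminal, the first pivot that witnesses its goodness. The true history then remains good, so the rule terminates within $K$ pivots.

Goodness can be evaluated by depth-first recursion. The depth is at most $K$. Each level stores one pivot and one sign matrix, and it tests consistency by Lemma \ref{LemCons}. Hence polynomial space suffices. ~$\Box$

\begin{Cor}\label{CorSmale}
If $\mathrm P=\mathrm{PSPACE}$, then (\ref{LP}) can be solved in time polynomial in $m+n$ by a real machine in the sense of \cite{BSS89}, and by a strongly polynomial algorithm for rational data. Consequently, a negative answer to Smale's ninth problem would imply $\mathrm P\neq\mathrm{PSPACE}$.
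\end{Cor}

\emph{Proof.} The input of the rule in Theorem \ref{ThmSpace} is a string of length polynomial in $m+n$, and the rule has at most $mn$ possible outputs. Under the hypothesis, it is computable in polynomial time. Run it from the slack basis, and run it again with $c=0$ if case (c) of Definition \ref{DefTerm} occurs. This takes $O(mnK)$ arithmetic operations and sign tests on the data. For rational data, we clear the denominators and use fraction-free pivoting \cite{E67}. The stored entries are then minors of the integer input matrix, up to sign, so all numbers have size polynomial in the size of the input. ~$\Box$

\vskip 0.05in

Thus polynomially many operations on the real data always suffice. What remains of Smale's problem in this approach is the cost of a computation on strings of signs, and we do not know how to carry it out in polynomial time.

\section{Proof of Theorem \ref{ThmPath}}

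We first prove a property of two dictionaries of the same program. It is the only consequence of consistency that the proof needs.

\subsection{Orthogonality of two dictionaries}

\begin{Lem}\label{LemTwo}
Let $B$ and $B'$ be bases of the same program, and let $k\in B\triangle B'\subseteq E\subseteq[p]$. If both dictionaries are terminal on $E\setminus\{k\}$, then at least one of them is terminal on $E$.
\end{Lem}

\emph{Proof.} By symmetry, we may assume that $k\in B\setminus B'$. Quantities belonging to $B'$ are marked by a prime. Suppose that neither dictionary is terminal on $E$.

Since $k\in B$, condition (b) on $E\setminus\{k\}$ would imply condition (b) on $E$ for $D(B)$. So one of the following holds.
\begin{itemize}
\item $D(B)$ satisfies (a) on $E\setminus\{k\}$, and $d_{kg}<0$. Then let $x=x^g$, so that $x_g=1$ and $x_f=d_{fg}$.
\item $D(B)$ satisfies (c) on $E\setminus\{k\}$ with a column $j$, and $d_{kj}<0$. Then let $x=x^j$, so that $x_g=0$ and $x_f>0$.
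\end{itemize}
In both cases, (\ref{col}) shows that $x\in\mathcal N(\Phi)$ satisfies
\begin{equation}\label{xs}
x_k<0,\qquad x_l\geq0\textrm{ for }l\in E\setminus\{k\},\qquad x_l=0\textrm{ for }l\in N\setminus E.
\end{equation}

Since $k\notin B'$, condition (c) on $E\setminus\{k\}$ would imply condition (c) on $E$ for $D(B')$. So one of the following holds.
\begin{itemize}
\item $D(B')$ satisfies (a) on $E\setminus\{k\}$, and $d'_{fk}>0$. Then let $\eta=(\eta')^f$, so that $\eta_f=1$ and $\eta_g=-d'_{fg}$.
\item $D(B')$ satisfies (b) on $E\setminus\{k\}$ with a row $i$, and $d'_{ik}>0$. Then let $\eta=(\eta')^i$, so that $\eta_f=0$ and $\eta_g>0$.
\end{itemize}
In both cases, (\ref{row}) and $B'\setminus E=B\setminus E$ show that $\eta\in\mathcal R(\Phi^T)$ satisfies
\begin{equation}\label{es}
\eta_k<0,\qquad\eta_l\geq0\textrm{ for }l\in E\setminus\{k\},\qquad\eta_l=0\textrm{ for }l\in B\setminus E.
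\end{equation}

By (\ref{xs}) and (\ref{es}), we have $\sum_{l\in[p]}\eta_lx_l\geq\eta_kx_k>0$. Since $\eta^Tx=0$, it follows that
\begin{equation}\label{neg}
\eta_fx_f+\eta_gx_g<0.
\end{equation}
For the pairs of conditions (a,b), (c,a) and (c,b), the left-hand side of (\ref{neg}) equals $\eta_g>0$, $x_f>0$ and $0$, respectively. Hence both dictionaries satisfy (a) on $E\setminus\{k\}$, and (\ref{neg}) reads $d_{fg}<d'_{fg}$.

Now take the basic solution $\bar x=(x')^g$ of $B'$ and the vector $\bar\eta=\eta^f$ of $B$. Both vanish at $k$ and are nonnegative on $E\setminus\{k\}$. Moreover, $\bar x$ vanishes on $N\setminus E$ and $\bar\eta$ vanishes on $B\setminus E$. Therefore
\[
0=\bar\eta^T\bar x\geq\bar\eta_f\bar x_f+\bar\eta_g\bar x_g=d'_{fg}-d_{fg}>0,
\]
which is a contradiction. ~$\Box$

\subsection{Construction of the path}

\begin{Lem}\label{LemInd}
Let $Y$ be pairwise consistent, let $E\subseteq[p]$, and let $B\in\textrm{dom}(Y)$. Then there is a $Y$-path from $B$, of length at most $|E|$, whose pivots involve only indices in $E$ and whose last set $T$ satisfies one of the following conditions: $T\notin\textrm{dom}(Y)$, or $Y(T)$ is terminal on $E$.
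\end{Lem}

\emph{Proof.} We use induction on $|E|$, for all $B$ simultaneously. If $Y(B)$ is terminal on $E$, then the path of length zero will do. This covers $E=\emptyset$, for which condition (a) is vacuous.

Otherwise, Lemma \ref{LemMove} gives a pivot $(k,j)$ with $k,j\in E$ that is admissible for $Y(B)$. Let $B'=B\triangle\{k,j\}$. If $B'\notin\textrm{dom}(Y)$, then the path $B,B'$ will do. If $B'\in\textrm{dom}(Y)$, we apply the induction hypothesis with the set $E\setminus\{k\}$ twice, once from $B$ and once from $B'$. Prefixing the pivot $(k,j)$ to the second path, we obtain two $Y$-paths
\[
B,\dots,T\qquad\textrm{and}\qquad B,B',\dots,T'.
\]
Both have length at most $|E|$ and involve only indices in $E$. If $T$ or $T'$ lies outside $\textrm{dom}(Y)$, we take the corresponding path.

In the remaining case, $Y(T)$ and $Y(T')$ are terminal on $E\setminus\{k\}$. The index $k$ is not involved in the first path, and it is involved exactly once in the second. Hence $k\in T\triangle T'\subseteq E$. By pairwise consistency, $Y(T)$ and $Y(T')$ are measurements of one program. By Lemma \ref{LemTwo}, one of them is terminal on $E$, and we take the corresponding path. ~$\Box$

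\vskip 0.05in

Theorem \ref{ThmPath} is the case $E=[p]$ of Lemma \ref{LemInd}. Note that the two subproblems in this proof are started from $B$ and from a neighbor of $B$. The least-index method starts the second subproblem where the first one ends, which is why the length of its path can double at each level.

\subsection{Extension to complementarity problems}

\emph{Proof of Theorem \ref{ThmLCP}.} Call the measurement $o(S)$ terminal on $E\subseteq[n]$ if $o(S)\cap E=\emptyset$. Every measurement is terminal on $\emptyset$. If $o(S)$ is not terminal on $E$, then there is a simple principal pivot with an index $k\in E$. This is the analogue of Lemma \ref{LemMove}.

We next check the analogue of Lemma \ref{LemTwo}. Let $k\in S\setminus S'$ and $S\triangle S'\subseteq E$, and let $(w,z)$ and $(w',z')$ be the solutions associated with $S$ and $S'$ for the same pair $(M,q)$. Suppose that $o(S)\cap E=o(S')\cap E=\{k\}$. Put $u=z-z'$, so that $Mu=w-w'$. Since $z_iw_i=z'_iw'_i=0$, we have
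\[
u_i(Mu)_i=-z_iw'_i-z'_iw_i\qquad\textrm{for all }i.
\]
This quantity is zero for $i\notin E$, because $S$ and $S'$ agree there. It is nonpositive for $i\in E\setminus\{k\}$. It is negative for $i=k$, because $z_k<0$, $w'_k<0$ and $z'_k=0$. However, for a P-matrix and any $u\neq0$, some $u_i(Mu)_i$ is positive \cite[Theorem 3.3.4]{CPS92}. This is a contradiction.

The proof of Lemma \ref{LemInd} uses only these facts, now with $B'=B\triangle\{k\}$. So every pairwise consistent partial table of measurements has, from every set in its domain, a path of at most $n$ simple principal pivots which ends outside the domain or at an empty measurement.

By Cramer's rule, the table $S\mapsto o(S)$ is determined by the signs of $(n+1)2^n$ determinants of degree at most $n$ in the $n^2+n$ entries of $(M,q)$. Theorem \ref{ThmSigns} shows that there are $2^{O(n^3)}$ such tables; this count is due to \cite{FGKS14}. We now proceed in phases as in the proof of Theorem \ref{ThmPivot}. Each phase has at most $n$ pivots, and it either solves (\ref{LCP}) or removes at least half of the remaining tables. This gives $O(n^4)$ pivots. If arbitrary sets may be measured, we measure only the last set of each path. A nonempty measurement there again removes at least half of the tables, which gives $O(n^3)$ measurements. ~$\Box$

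\section{Conclusions}

We have treated the sign patterns of dictionaries as measurements of an unknown linear program. Real programs have only $2^{O(mn(m+n))}$ sign tables, and the majority table of any collection of them contains a short admissible path to a predicted certificate or to an informative measurement. These two facts give a criss-cross rule with polynomially many pivots and algebraic computation trees of polynomial depth for linear programming. This settles the nonuniform version of Smale's ninth problem. The same approach gives a polynomial pivot bound for P-matrix linear complementarity problems and a quasi-polynomial pivot bound for the simplex method. In the uniform setting, we have shown that the criss-cross pivots can be selected in polynomial space. Selecting them in polynomial time would yield a strongly polynomial algorithm, and this is left open.

\end{document}
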